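\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{{\overline{\mathbb Q}}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\G}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\D}{{\mathbf D}}
\newcommand{\e}{{\mathbf e}}
\newcommand{\x}{{\mathbf x}}
\newcommand{\bE}{{\mathbf E}}
\newcommand{\bU}{{\mathbf U}}
\newcommand{\bV}{{\mathbf V}}
\newcommand{\bN}{{\mathbf N}}
\newcommand{\bd}{{\boldsymbol\delta}}
\newcommand{\bxi}{{\boldsymbol\xi}}
\newcommand{\sh}{{\mathsf h}}
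\newcommand{\fq}{\mathfrak q}
\newcommand{\fp}{\mathfrak p}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\codim}{codim}

\title[Mahler's method in several variables: optimal measures]{Mahler's method in several variables: optimal measures of algebraic independence across bases and points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Adamczewski and Faverjon proved that transcendental values of Mahler functions are algebraically independent when the bases, or the points, are multiplicatively independent. We prove a quantitative form of their theorem, whose exponent is optimal up to a constant factor in each partial degree. It holds for every finite family in the field generated by all values of all Mahler functions at algebraic points. For instance, the sum of two irrational numbers that are automatic in bases $2$ and $3$ respectively is an $S$-number. The proof uses the subspace theorem to transfer the problem to a multiplicity estimate.
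\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $q\geq2$ be an integer. A series $f\in\Q[[z]]$ is a \emph{$q$-Mahler function} if $f(z),f(z^q),f(z^{q^2}),\ldots$ span a finite-dimensional space over $\Q(z)$. Such a series has its coefficients in a number field, converges near the origin, and extends meromorphically to the unit disc. An \emph{$M$-value} is a number $f(\alpha)$, where $f$ is a Mahler function and $\alpha$ is an algebraic number with $0<|\alpha|<1$ which is not a pole of $f$. We write $\mathbb M$ for the field generated by all $M$-values. It contains every real number whose expansion in some integer base is generated by a finite automaton. Two pairs $(q,\alpha)$ and $(q',\alpha')$ are \emph{equivalent} if $q,q'$ are multiplicatively dependent and $\alpha,\alpha'$ are multiplicatively dependent.

Let $f_1(\alpha_1),\ldots,f_r(\alpha_r)$ be transcendental $M$-values, where $f_i$ is $q_i$-Mahler. The main theorem of Adamczewski and Faverjon in \cite[Theorem 1.7]{AF18} states that these numbers are algebraically independent if the $f_i$ are regular singular and one of the following holds:
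\begin{itemize}
\item[(i)] the $\alpha_i$ are multiplicatively independent;
\item[(ii)] the $q_i$ are pairwise multiplicatively independent.
\end{itemize}
The subject has since developed in two directions.

\begin{itemize}
\item[(A)] The qualitative question is settled. The same authors removed the regular singularity assumption in \cite{AF26} and weakened (i) in \cite{AFad}. They recently proved that the algebras of $M$-values attached to pairwise inequivalent pairs $(q,\alpha)$ are linearly disjoint \cite{AFld}.

\medskip
\item[(B)] Quantitative results concern a single pair $(q,\alpha)$. Following Nesterenko \cite{Ne85}, Becker \cite{Be91} and Nishioka \cite{Ni91} obtained measures for the values, at a regular point, of an algebraically independent solution of a Mahler system. Adamczewski and Faverjon \cite{AFme,AFli} extended them to arbitrary $q$-Mahler functions at a common point. Their lower bound for a polynomial $P$ of degree $D$ is $c(D)H(P)^{-CD^\tau}$, where $\tau$ is the transcendence degree of the functions together with all their iterates $f_i(z^{q^\ell})$.
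\end{itemize}

For general Mahler functions we know of no measure involving two inequivalent pairs, which is the situation of \cite{AF18}. This paper gives one, with the best possible order of magnitude for the exponent.

As usual, $H(P)$ is the maximum modulus of the coefficients of $P$. For $\bxi=(\xi_1,\ldots,\xi_m)\in\mathbb C^m$ and a tuple $\D=(D_1,\ldots,D_m)$ of positive integers, set
$$
N(\bxi;\D)=\max\Big\{\prod_{i\in I}D_i \;:\; (\xi_i)_{i\in I}\text{ is algebraically independent over }\mathbb Q\Big\}.
$$

\begin{thm}\label{thm:main}
Let $\xi_1,\ldots,\xi_m\in\mathbb M$. There is a constant $C>0$, and for every $\D$ a constant $c(\D)>0$, with the following property. If $P\in\Z[X_1,\ldots,X_m]$ has degree at most $D_i$ in each $X_i$, then either $P(\bxi)=0$ or
$$
|P(\bxi)|\geq c(\D)\,H(P)^{-C\,N(\bxi;\D)}.
$$
\end{thm}

For polynomials of total degree at most $D$, the exponent is thus $CD^t$, where $t$ is the transcendence degree of the numbers $\xi_1,\ldots,\xi_m$ themselves.

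\begin{rem}
The exponent is optimal up to the value of $C$, for every $\bxi$ and every $\D$. Indeed, apply the box principle to the monomials in a subfamily realizing $N(\bxi;\D)$. It shows that no exponent smaller than $(N(\bxi;\D)-1)/2$ is possible.
\end{rem}

The theorem of \cite{AF18} now takes the following form. Each of (i) and (ii) implies the assumption on the pairs.

\begin{coro}\label{coro:measure}
For $1\le i\le r$, let $f_i$ be a $q_i$-Mahler function and let $f_i(\alpha_i)$ be a transcendental $M$-value. Assume that the pairs $(q_i,\alpha_i)$ are pairwise inequivalent. Then there are positive constants $C$ and $c(\D)$ such that
$$
|P(f_1(\alpha_1),\ldots,f_r(\alpha_r))|\geq c(\D)\,H(P)^{-CD_1\cdots D_r}
$$
for all $\D$ and all nonzero $P\in\Z[X_1,\ldots,X_r]$ of degree at most $D_i$ in each $X_i$.
\end{coro}

The case $m=1$ locates the whole field $\mathbb M$ in Mahler's classification. For a single $M$-value, the next statement is conjectured in \cite{AFme}. Our interest lies in sums, products and quotients of values attached to different bases and points.

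\begin{coro}\label{coro:S}
Every transcendental element of $\mathbb M$ is an $S$-number. In particular, $\mathbb M$ contains no Liouville number.
\end{coro}

\begin{rem}
Our constant $c(\D)$ is ineffective, because it comes from the subspace theorem. In this respect the result of \cite{AFli} for a single pair, where the dependence on the degree is explicit, is not superseded.
\end{rem}

Let us describe the proof and the origin of its ingredients. Iterating the functional equations expresses $\bxi$ through matrices $a_i$ and values of Mahler functions at points $z_i=\alpha_i^{q_i^{k_i}}$. We take the heights of $a_i$ and $z_i$ to be a small fraction of $\log H(P)$. Since the $z_i$ are $S$-units, the subspace theorem turns a very small value of $P$ into polynomials that vanish formally to a very high order. A multiplicity estimate excludes these.

The subspace theorem was brought to bear on Mahler's method by Corvaja and Zannier \cite{CZ05}. The device of multiplying by many monomials before applying it comes from \cite{BCZ}, and from the theory of moving targets \cite{RV}. Treating the entries of the $a_i$ as variables is an idea of \cite{AF26}. Our estimate in one variable adapts the method of Nesterenko and Nishioka \cite[Chapter 4]{Ni96}, with multiplicities as in \cite{Ph86}. Our normal form for systems is a variant of the reduced forms of difference Galois theory \cite{vdPS,Ro18}. We do not use the lifting and purity theorems, and the proof recovers the linear disjointness over $\Q$ established in \cite{AFld}.

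In Section~\ref{sec:red} we put Mahler systems in normal form. Section~\ref{sec:mult} contains the multiplicity estimates and Section~\ref{sec:transfer} the transfer principle. In Section~\ref{sec:indep} we show that the matrices $a_i$ are independent of the points $z_i$. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}. The corollaries and an example are in Section~\ref{sec:coro}.

\section{Reduced Mahler systems}\label{sec:red}

Write $\Q^\times$ as the direct product of the group of roots of unity and a uniquely divisible group $\mathcal T$, fixed once and for all. Let $\mathbb E=\bigcup_n\Q(z^{1/n})$. Let $\mathbb H$ be the field of Hahn series, that is, of sums $\sum_{u\in\mathbb Q}c_uz^u$ with coefficients in $\Q$ and well-ordered support. Given $q$, the map $\sigma:z\mapsto z^q$ is an automorphism of both fields. For a matrix $A(z)$ we set $A_k(z)=A(z)A(z^q)\cdots A(z^{q^{k-1}})$. The \emph{locus} of a point over a field is the smallest closed set defined over that field which contains it. The point is \emph{generic} in its locus.

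\begin{defi}\label{def:red}
A \emph{reduced system} consists of an equation $F(z)=A(z)F(z^q)$, with $A\in{\rm GL}_d(\Q(z))$ and $F\in\Q[[z]]^d$, and of a point $\alpha\in\mathcal T$ with $0<|\alpha|<1$, satisfying the following conditions.
\begin{itemize}
\item[(R1)] The point $\alpha$ lies in the disc of convergence of $F$, and $A$ is defined and invertible at $\alpha^{q^k}$ for all $k\geq0$.
\item[(R2)] There are a connected algebraic group $\cH\subset{\rm GL}_d$ over $\Q$, a matrix $B\in{\rm GL}_d(\Q)$ normalizing $\cH$, and a point $\Phi\in\cH(\mathbb H)$, generic in $\cH$ over $\mathbb E$, such that $A\,\sigma(\Phi)=\Phi B$. The Zariski closure $\mathcal B$ of the group generated by $B$ is connected.
\item[(R3)] We have $F=\Phi\e=\phi\,\e$, where $\e\in\Q^d$, $B\e=\e$, $\phi\in\cH(\Q[[z]])$ and $\phi(0)=1$.
\end{itemize}
\end{defi}

For a reduced system, let $\G$ be the connected group $\cH\mathcal B$, and let $Y$ be the Zariski closure of $\cH\e=\G\e$. We have
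\begin{equation}\label{eq:Ak}
A_k(z)=\Phi(z)B^k\Phi(z^{q^k})^{-1}\in\cH B^k .
\end{equation}
The point $F(z)$ is generic in $Y$ over $\Q(z)$, hence over $\Omega(z)$ for every field of constants $\Omega\supset\Q$. Also $F(\alpha)\in Y$.

\begin{prop}\label{prop:red}
Given finitely many $M$-values, there are reduced systems, indexed by $1\le i\le r$, with pairwise inequivalent pairs $(q_i,\alpha_i)$, such that the following holds. Each value attached to a pair equivalent to $(q_i,\alpha_i)$ is a $\Q$-linear combination of the coordinates of $F_i(\alpha_i)$, and each given value is of this kind for some $i$.
\end{prop}

We use two known results. The first, due to Roques \cite{Ro21}, says that for every $A\in{\rm GL}_d(\Q(z))$ there are $\Phi\in{\rm GL}_d(\mathbb H)$ and $B\in{\rm GL}_d(\Q)$ with $A\sigma(\Phi)=\Phi B$. The second follows from the theorems of Tsen and Steinberg \cite[III.2.3]{Se}: a torsor under a connected linear algebraic group over $\mathbb E$ has an $\mathbb E$-point.

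\begin{lem}\label{lem:const}
Let $M\in{\rm GL}_n(\Q)$. A vector $x\in\mathbb H^n$ with $\sigma(x)=Mx$ is constant. A subspace $W\subset\mathbb H^n$ with $\sigma(W)=MW$ is defined over $\Q$.
\end{lem}

\begin{proof}
The support of $x$ is well-ordered and stable under multiplication by $q^{\pm1}$, so it is contained in $\{0\}$.

Let $p$ be a Pl\"ucker vector of $W$ of valuation $0$, with constant term $p_0$. Then $\sigma(p)=\mu M'p$, where $M'$ is constant and invertible and $\mu$ has valuation $0$. Thus $p_0$ is an eigenvector of $M'$, and $\sigma(p_0\wedge p)$ has the same valuation as $p_0\wedge p$. This valuation is positive and is multiplied by $q$ under $\sigma$. Hence $p_0\wedge p=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:red}]
We treat each equivalence class separately. Recall that $q$-Mahler and $q^n$-Mahler functions are the same. Recall also that $f(\zeta z^n)$ is $q$-Mahler when $f$ is and $\zeta$ is a root of unity. So we may assume that all our values are values of $q$-Mahler functions at one point $\alpha\in\mathcal T$.

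These functions are $\Q(z)$-linear combinations of the coordinates of a power series solution $F$ of a system $F(z)=A(z)F(z^q)$. For large $k$, condition (R1) holds at $\alpha^{q^k}$. Express the functions in terms of $F(z^{q^k})$ and take Laurent expansions at $\alpha$. This shows that our values are $\Q$-linear combinations of the values at $\alpha^{q^k}$ of the coordinates of $F$ and of finitely many derivatives. Adding derivatives gives a block triangular system with no new singularity in $\mathbb C^\times$. We may therefore assume that (R1) holds and that our values are linear combinations of the coordinates of $F(\alpha)$.

This property survives three operations, provided that the point is then replaced by a high iterate. We may iterate the system. We may replace $z$ by $z^n$ and $\alpha$ by its $n$th root in $\mathcal T$. We may apply a gauge transformation $F\mapsto g^{-1}F$ with $g\in{\rm GL}_d(\Q(z))$. In particular, gauge transformations over $\mathbb E$ are allowed.

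Take $\Phi$ and $B$ from Roques' theorem. Let $\mathcal V\subset{\rm GL}_d$ be the locus of $\Phi$ over $\mathbb E$, so that $\sigma(\mathcal V)=A^{-1}\mathcal VB$. The variety $\cH=\Phi^{-1}\mathcal V$ over $\mathbb H$ satisfies $\sigma(\cH)=B^{-1}\cH B$. Apply Lemma~\ref{lem:const} to the polynomials of bounded degree in its ideal. We find that $\cH$ is defined over $\Q$, and so $B^{-1}\cH B=\cH$. For $g\in\cH(\Q)$ we have $\Phi g\in\mathcal V$. Hence $\mathcal Vg\subset\mathcal V$ by genericity, that is, $\cH g\subset\cH$. So $\cH$ is a closed submonoid of ${\rm GL}_d$, and therefore a group. The variety $\mathcal V$ is an $\cH$-torsor.

The algebraic closure of $\mathbb E$ in $\mathbb E(\Phi)$ is a finite extension $\mathbb E(\beta)$ stable under $\sigma$. We check that it equals $\mathbb E$ (compare \cite{Ro18}). After replacing $z$ by a root, we may assume that $\beta$ has the same degree over $\Q(z)$ as over $\mathbb E$. Let $\Sigma\subset\Q^\times$ be the set of nonzero finite branch points of $\beta$. The corresponding set for $\sigma(\beta)$ is the preimage of $\Sigma$ under $z\mapsto z^q$. The two sets coincide, because $\mathbb E(\beta)=\mathbb E(\sigma\beta)$ and $\mathbb E/\Q(z)$ is unramified over $\Q^\times$. So $\Sigma$ is empty and $\beta\in\mathbb E$.

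It follows that $\mathcal V$ is geometrically irreducible. Hence $\cH$ is connected and $\mathcal V$ has a point $g$ over $\mathbb E$. After the gauge transformation $g$, the matrix $\Phi$ is generic in $\cH$ over $\mathbb E$. Iterating the system makes $\mathcal B$ connected, which gives (R2).

The vector $\e=\Phi^{-1}F$ satisfies $\sigma(\e)=B^{-1}\e$, so it is constant and fixed by $B$. The equation $\phi\,\e=F$ has the solution $\Phi\in\cH(\mathbb H)$. It thus has a solution $\phi$ in $\cH$ over the algebraically closed field of Puiseux series. Since $\cH$ is a rational variety and a group, $\phi$ can be approximated arbitrarily well by points $g\in\cH(\mathbb E)$. Choose $g$ with $(g^{-1}\phi)(0)=1$. The gauge transformation $g$ preserves (R2), and a last substitution $z\mapsto z^n$ gives (R3).
\end{proof}

\section{Multiplicity estimates}\label{sec:mult}

Let $Z\subset\mathbb A^m$ be a geometrically irreducible variety of dimension $s$ over a field $\K$. Define $N(Z;\D)$ as in the introduction, using algebraic independence of the coordinate functions on $Z$. Let $\K[Z]_\D$ be the space of functions induced on $Z$ by polynomials with partial degrees at most $\D$. Let $\deg_\D Z$ be the degree of the closure of $Z$ in $(\mathbb P^1)^m$ with respect to $\cO(\D)$.

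This degree is a linear combination of the products $\prod_{i\in I}D_i$ over the transcendence bases $I$, with positive integer coefficients independent of $\D$. Moreover, the degree of a nondegenerate projective variety exceeds its codimension, so $\dim\K[Z]_\D\le\deg_\D Z+s$. Hence there is $C$, independent of $\D$, such that
\begin{equation}\label{eq:hilb}
\deg_\D Z\text{ and }\dim\K[Z]_\D\text{ both lie between }N(Z;\D)\text{ and }CN(Z;\D).
\end{equation}

\subsection{One variable}

Fix a reduced system, a field $\K_0\supset\Q$, and an irreducible affine $\Q$-variety $Y'$. Fix also a rational map $\psi=(\psi_1/\psi_0,\ldots,\psi_m/\psi_0)$ from $Y\times Y'$ to $\mathbb A^m$, where the $\psi_i$ are polynomials over $\K_0$.

Let $a$ be a generic point of $\G$ over $\K_0$, and let $\K$ be a field containing $\K_0(a)$. Let $y'$ be a generic point of $Y'$ over $\K$, and put $\Omega=\K(y')$. Since $aF(0)=a\e$ is generic in $Y$ over $\K_0(y')$, we have
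$$
\x(z):=\psi(aF(z),y')\in\Omega[[z]]^m .
$$
Let $Z$ be the locus of $\x(0)$ over $\K_0$, which is the closure of the image of $\psi$. Let $Z'\subset Z$ be the locus of $\x(0)$ over $\K$. Set $\rho(\D)=N(Z;\D)/N(Z';\D)\geq1$.

\begin{prop}\label{prop:one}
There are constants $C$ and $C_\D$, the first independent of $\D$ and both independent of $\K$, with the following property. Let $R\in\K[z,X]$ have degree at most $n$ in $z$ and partial degrees at most $\D$ in $X$. If $R$ does not vanish on $\mathbb A^1\times Z$, then
$$
\ord_zR(z,\x(z))\le C\rho(\D)\,n+C_\D .
$$
\end{prop}

\begin{proof}
The statement asserts that certain linear maps are injective, so we may assume that $\K=\K_0(a)$. The point $(aF(z),y')$ is generic in $Y\times Y'$ over $\K(z)$, so $\x(z)$ is generic in $Z$ over $\K(z)$. The \emph{order} of $S\in\K[z,X]$ will mean that of $S(z,\x(z))$. The order $U$ of $R$ is finite, and we may assume that $U\geq1$.

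Put $s=\dim Z$ and $s'=\dim Z'$. Let $\lambda$ be a large integer, to be fixed independently of $\D$. Set $\bd=\lambda\D$, $L=\max_i\delta_i$ and $\rho=\rho(\bd)=\lambda^{s-s'}\rho(\D)$. Let $\cP$ be the space of polynomials in $a$ over $\K_0$ of total degree at most $L$. Below, the constants $C$ depend on neither $\lambda$ nor $\D$.

\smallskip
\emph{Step 1: leading coefficients.} The substitution $a\mapsto a\phi(z)^{-1}$ defines a $\K_0(y')$-homomorphism $\Omega\to\Omega[[z]]$ which is the identity modulo $z$. Extend it to $\Omega[[z]]$ by fixing $z$. It preserves leading terms and, by (R3), it sends $\x(z)$ to $\x(0)$. So the leading coefficient of $S(z,\x(z))$ always lies in $\K[\x(0)]$.

If $S$ has coefficients in $\cP$ and partial degrees at most $\bd$, this leading coefficient lies in $\cP\cdot\K_0[\x(0)]_\bd$. Apply \eqref{eq:hilb} to the locus of $(a,\x(0))$ and the degrees $(L,\ldots,L,\bd)$. As $L\geq\delta_i$, the largest product is obtained by starting with a transcendence basis of $\K_0(a)$. So this space has dimension at most $CL^{\dim\G}N(Z';\bd)$ over $\K_0$.

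\smallskip
\emph{Step 2: auxiliary polynomials.} Consider the polynomials $S$ as above with $\deg_zS<n_0$. Modulo the ideal of $Z$, they form a $\K_0$-space of dimension at least $C^{-1}n_0L^{\dim\G}N(Z;\bd)$. By Step 1, its nonzero elements have at least $C^{-1}n_0\rho$ distinct orders. So for large $n_0$, one of them, say $R_0(a,z,X)$, has finite order $V\geq C^{-1}n_0\rho$.

Let $\Delta_\ell(z)$ be a common denominator of $A_\ell(z)$, of degree at most $Cq^\ell$, with $\Delta_0=1$. Set
$$
R_\ell=\Delta_\ell(z)^L\,R_0(aA_\ell(z),z^{q^\ell},X)\in\K[z,X].
$$
The substitution $(a,z)\mapsto(aA_\ell(z),z^{q^\ell})$ fixes $aF(z)$, and hence $\x(z)$. Multiply $R_0(a,z,\x(z))$ by the unit $\psi_0(aF(z),y')^{\delta_1+\cdots+\delta_m}$. The result is a series in $z$ whose coefficients are polynomial functions of degree at most $CL$ on $\G$, defined over $\K_0(y')$.

Right translation by $A_\ell(z)\in\G(\Q(z))$ acts on the space of these functions by a matrix. This matrix and its inverse have poles of order at most $CLq^\ell$ at $z=0$. So the order $V_\ell$ of $R_\ell$ satisfies $|V_\ell-q^\ell V|\le CLq^\ell$. We fix $n_0$ large compared with $L$, and obtain
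\begin{equation}\label{eq:aux}
\tfrac12q^\ell V\le V_\ell\le2q^\ell V,\qquad \deg_zR_\ell\le2n_0q^\ell\le CV_\ell/\rho .
\end{equation}

\smallskip
\emph{Step 3: B\'ezout's theorem.} Let $\cO$ be the local ring of $\mathbb A^1\times Z$, over $\K$, along $\{0\}\times Z'$. It is regular, because $\x(0)$ is a smooth point of $Z$. It embeds in $\Omega[[z]]$, and we let $\fq$ be the ideal of its elements of order at least $U$.

By Step 1, all leading coefficients lie in the residue field of $\cO$. So $\cO/\fq$ has length $U$, and its ideals are generated by the powers of $z$. As $\cO$ is Cohen--Macaulay, the Samuel multiplicity of $\fq$ is at least $U$ \cite[Theorems 14.14 and 17.11]{Ma}.

Put $n'=\lceil V_0+CU/\rho\rceil$, with $C$ as in \eqref{eq:aux}, and $b=4q$. Let $W\subset\mathbb A^1\times Z$ be an irreducible subvariety containing $\{0\}\times Z'$, with ideal $I_W\subset\cO$. Let $\mult W$ be the multiplicity of $\fq$ on $\cO/I_W$. Let $\deg W$ be the degree of its closure in $\mathbb P^1\times(\mathbb P^1)^m$ with respect to $\cO(n',\bd)$. We claim that
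\begin{equation}\label{eq:claim}
\mult W\le b^{\dim W-s'}\,\deg W/N(Z';\bd).
\end{equation}

For $W=\{0\}\times Z'$ this follows from \eqref{eq:hilb}. Otherwise write $\fq+I_W=\fq+z^j\cO$ with $1\le j\le U$. We look for a polynomial $S\notin I_W$ with degrees at most $(n',\bd)$ and with $S^b\in\fq+I_W$.
\begin{itemize}
\item If $z\in I_W$, then $j=1$. We take one of a fixed set of generators of the ideal of $Z'$. Its degrees are at most $\bd$ if $\lambda$ is large.
\item If $z\notin I_W$ and $j\le V_0$, we take $S=z^j$.
\item If $j>V_0$, we choose $\ell$ with $V_\ell<j\le V_{\ell+1}$ and take $S=R_\ell$. Its order is less than $j$, so $S\notin I_W$. By \eqref{eq:aux}, $bV_\ell\geq j$ and $\deg_zS\le n'$.
\end{itemize}
Let $W_i$ be the components containing $\{0\}\times Z'$ of the divisor of $S$ on $W$, with multiplicities $m_i$. Dividing by a parameter that lies in $\fq$ cannot lower the multiplicity of $\fq$ \cite[Theorem 14.9]{Ma}. Applied to $S^b$, this and the associativity formula \cite[Theorem 14.7]{Ma} give
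$$
\mult W\le b\sum m_i\mult W_i .
$$
Since $\sum m_i\deg W_i\le\deg W$, we get \eqref{eq:claim} by induction on $\dim W$.

Finally, $R\in\fq$, and the divisor of $R$ on $\mathbb A^1\times Z$ has degree at most $(n+sn'/\lambda)\deg_\bd Z$. The same argument, together with \eqref{eq:claim} and \eqref{eq:hilb}, gives
$$
U\le C\rho\,(n+n'/\lambda)\le C\rho\,n+C\rho\,(V_0+1)+CU/\lambda .
$$
It remains to fix $\lambda\geq2C$.
\end{proof}

\subsection{Several variables}\label{sec:several}

Let $\Lambda$ be a finite-dimensional $\mathbb Q$-vector space, written multiplicatively, and let $v:\Lambda\to\mathbb R$ be a homomorphism. Let $z_1,\ldots,z_r\in\Lambda$ be pairwise independent, with $0<v(z_i)\le\varepsilon$. We do not assume that they are globally independent.

A \emph{series} is a formal sum $\sum_{\gamma\in\Lambda}c_\gamma\gamma$ supported in a set $\Sigma\,z_1^{S_1}\cdots z_r^{S_r}$, where $\Sigma$ is finite and the $S_i\subset\mathbb Q$ are well-ordered. Let $w:\Lambda\to\mathbb R$ be a homomorphism which is positive on the $z_i$ that occur. By Neumann's lemma, the values of $w$ on $\Sigma\times\prod S_i$ form a well-ordered set, and each is taken finitely many times. So products of series make sense. Moreover, a nonzero series has a \emph{$w$-initial part}, the finite sum of its terms of least weight. We write $\ord$ for the minimum of $v$ on the support.

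Pairwise independence gives a homomorphism $u:\Lambda\to\mathbb R$ for which the numbers $\theta_i=-u(z_i)/v(z_i)$ are distinct. We number the $z_i$ so that $\theta_1<\cdots<\theta_r$. The constants in our applications can be chosen uniformly over the finitely many numberings.

\begin{lem}\label{lem:degen}
For $0\le j\le r$, let $\bE_j\subset\bU_j$ be finite-dimensional spaces over a field $\K$. For $j\geq 1$, let $T_j$ be a linear map from $\bU_{j-1}$ to the Hahn series in $z_j$ with nonnegative exponents and coefficients in $\bU_j$. Extend $T_j$ to series termwise. Assume the following, with $C_j\geq1$.
\begin{itemize}
\item[(H1)] If $x\in\bE_{j-1}\otimes\K[z_j^{\mathbb Q}]$ is nonzero with exponents in $[0,n]$, then $T_jx$ has order at most $C_jn+C'$ in $z_j$.
\item[(H2)] If $x\in\bE_0\otimes\K[\Lambda]$ and $w$ is positive on $z_1,\ldots,z_j$, then the $w$-initial part of $T_j\cdots T_1x$ has its coefficients in $\bE_j$.
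\end{itemize}
Then every nonzero $x\in\bE_0\otimes\K[\Lambda]$ supported in $\{y\le v\le y+n\}$ satisfies
$$
\ord(T_r\cdots T_1x)\le y+C_1\cdots C_r\,(n+rC'\varepsilon).
$$
\end{lem}

\begin{proof}
Put $w_\theta=u+\theta v$, so that $w_\theta(z_i)=(\theta-\theta_i)v(z_i)$. Put also $x_j=T_j\cdots T_1x$, $\theta_0=-\infty$, $n_0=n$ and $n_j=C_jn_{j-1}+C'\varepsilon$. Every $x_j$ is supported in $\{v\geq y\}$. We show by induction that $x_j\neq0$ and that, for $\theta>\theta_j$, its $w_\theta$-initial part is supported in $\{v\le y+n_j\}$. This is clear for $j=0$.

Let $\bar x$ be the $w_{\theta_j}$-initial part of $x_{j-1}$. It has coefficients in $\bE_{j-1}$ by (H2), and it is supported in $\{y\le v\le y+n_{j-1}\}$. Split $\bar x$ along the cosets of $z_j^{\mathbb Q}$ and apply (H1) to one piece. We find that $T_j\bar x$ contains a monomial $\gamma_0$ with $v(\gamma_0)\le y+n_j$.

Since $w_{\theta_j}(z_j)=0$, the map $T_j$ preserves $w_{\theta_j}$-weights. So $\gamma_0$ occurs in $x_j$ and minimizes $w_{\theta_j}$ on its support. If $\theta>\theta_j$, every $\gamma$ in this support with $v(\gamma)>v(\gamma_0)$ therefore has $w_\theta(\gamma)>w_\theta(\gamma_0)$. This completes the induction, and the case $j=r$ gives the lemma.
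\end{proof}

From now on we fix reduced systems indexed by $1\le i\le r$. We write $\cH=\prod\cH_i$, $\G=\prod\G_i$ and $Y=\prod Y_i$. Our first application is a rough estimate.

\begin{coro}\label{coro:hahn}
Given $L$, there is a constant $C$, depending only on $L$ and the systems, with the following property. Let $x$ be a nonzero function on $\cH$, of degree at most $L$ on each factor, with coefficients in $\Q[\Lambda]$ supported in $\{y\le v\le y+n\}$. Then
$$
\ord x(\Phi_1(z_1),\ldots,\Phi_r(z_r))\le y+C(n+\varepsilon).
$$
\end{coro}

\begin{proof}
Let $\bE_j=\bU_j$ be the space of such functions, with constant coefficients, on $\prod_{i>j}\cH_i$. Let $T_j$ be evaluation at $\Phi_j(z_j)$, multiplied by a fixed power of $z_j$. Then (H2) is trivial.

For (H1), let $f_1,\ldots,f_M$ be the values at $\Phi_j$ of a basis of the functions of degree at most $L$ on $\cH_j$. By (R2), they are linearly independent over $\mathbb E$ and span a $\sigma$-stable space over $\Q(z)$. Let $f=\sum x_if_i$, where the $x_i\in\Q[z^{\mathbb Q}]$ are not all zero and have exponents in $[0,n]$. Then $f\ne0$. Cramer's rule gives a nontrivial relation $\sum_{i=0}^Mp_i\sigma^i(f)=0$, where the $p_i\in\Q[z^{\mathbb Q}]$ have exponents in $[0,C(n+1)]$. Two nonzero terms of this relation have the same order. Hence $\ord_zf\le C(n+1)$.
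\end{proof}

Now let $\Psi=(\Psi_1/\Psi_0,\ldots,\Psi_m/\Psi_0)$ be a rational map from $Y$ to $\mathbb A^m$, where the $\Psi_i$ are polynomials over $\Q$. Let $Z$ be the closure of its image. Given $\D$, let $E_1,\ldots,E_M$ be a maximal linearly independent family among the polynomial functions
\begin{equation}\label{eq:E}
\Psi_0^{D_1+\cdots+D_m}\prod_{i=1}^m(\Psi_i/\Psi_0)^{\nu_i},\qquad 0\le\nu_i\le D_i ,
\end{equation}
on $Y$. We say that a point $a=(a_1,\ldots,a_r)$ of $\G$, with coordinates in an extension of $\Q$, is \emph{saturated} if two conditions hold. Each $a_i$ is generic in $\G_i$ over $\Q$, and the locus of $a$ over $\Q$ is stable under right multiplication by $\cH$.

\begin{prop}\label{prop:several}
There are constants $C_0$ and $C_\D$, the first depending only on the systems and $\Psi$ and the second also on $\D$, with the following property. Let $a$ be saturated and put $\K=\Q(a)$. Let $x_1,\ldots,x_M\in\K[\Lambda]$ be supported in $\{y\le v\le y+n\}$ and not all zero. Then
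$$
\ord\sum_{\nu=1}^Mx_\nu E_\nu(a_1F_1(z_1),\ldots,a_rF_r(z_r))\le y+C_0N(Z;\D)\,(n+C_\D\varepsilon).
$$
\end{prop}

\begin{proof}
Put $Y_{>j}=\prod_{i>j}Y_i$. Let $\bU_j$ be the space of functions over $\K$ on $Y_{>j}$ of degree at most $\max_\nu\deg E_\nu$. Let $\bE_j$ be spanned by the functions $E_\nu(a_1\e_1,\ldots,a_j\e_j,\cdot)$. Let $T_j$ be the substitution of $a_jF_j(z_j)$ for the variable of $Y_j$. Let $Z_j$ be the closure of $\Psi(a_1\e_1,\ldots,a_j\e_j,Y_{>j})$. Thus $Z_0=Z$ and $Z_r$ is a point.

The set $a_i\cH_i\e_i$ is dense in $Y_i$. Since $a$ is saturated, it follows that $(a_1\e_1,\ldots,a_{j-1}\e_{j-1},a_j)$ is generic in $Y_1\times\cdots\times Y_{j-1}\times\G_j$. So Proposition~\ref{prop:one} applies to the $j$th system, with
$$
\K_0=\Q(a_1\e_1,\ldots,a_{j-1}\e_{j-1}),\qquad Y'=Y_{>j},\qquad \psi=\Psi(a_1\e_1,\ldots,a_{j-1}\e_{j-1},\cdot,\cdot).
$$
Up to isomorphism, these data do not depend on $a$. After splitting exponents into classes modulo $\Z$, we obtain (H1) with $C_j=CN(Z_{j-1};\D)/N(Z_j;\D)$. The product of the $C_j$ is $C^rN(Z;\D)$.

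For (H2), consider the substitution $a_i\mapsto a_i\phi_i(z_i)^{-1}$ for $i\le j$, the other $a_i$ being fixed. It is well defined on $\K$, because the locus of $a$ is stable under $\cH$ and $\phi_i(0)=1$. Applied to the coefficients of a series, it only adds terms of larger weight, so it preserves $w$-initial parts. It sends $a_iF_i(z_i)$ to $a_i\e_i$ for $i\le j$. Hence it turns $T_j\cdots T_1x$ into a series all of whose coefficients lie in $\bE_j$. This proves (H2), and Lemma~\ref{lem:degen} concludes.
\end{proof}

\section{A transfer principle}\label{sec:transfer}

Fix a nonprincipal ultrafilter on $\mathbb N$. For a set $X$, let ${}^*X$ be the corresponding ultrapower, that is, the set of sequences in $X$ modulo equality on a member of the ultrafilter. All limits are taken along the ultrafilter.

Let $K\subset\mathbb C$ be a number field of degree $\kappa$. The fields ${}^*K$ and $\Q$ are linearly disjoint over $K$. Let $S$ be a finite set of places containing the archimedean ones. By an \emph{$S$-unit} we mean an element of ${}^*\cO_S^\times$.

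A \emph{scale} is a sequence $\sh$ of positive real numbers tending to infinity. Let $h$ denote the absolute logarithmic Weil height, taken projectively for tuples. For a number or a tuple $c$, set
$$
v(c)=\lim\frac{-\log|c|}{\sh},\qquad \hat h(c)=\lim\frac{h(c)}{\sh},
$$
where $|\cdot|$ is the maximum modulus. In this section all algebraic numbers have finite $\hat h$. On such numbers, $v$ is a real valuation which is trivial on $K$. In the next lemma, $|\cdot|$ may be replaced by any absolute value of $K$ extending a standard one on $\mathbb Q$.

\begin{lem}\label{lem:sub}
Let $c\in{}^*K^M$ be nonzero and let $\gamma_1,\ldots,\gamma_n$ be $S$-units. Assume that $\gamma_1c_{j_1},\ldots,\gamma_nc_{j_n}$ are linearly independent over $K$. Let $b_1,\ldots,b_n$ be any basis of their $K$-span. Then
$$
\sum_iv(b_i)\le\sum_iv(\gamma_i)+n\big(v(c)+\kappa\hat h(c)\big).
$$
\end{lem}

\begin{proof}
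Let $\fp_0$ be the place defining $v$. We may assume that $\fp_0\in S$. Let $\|\cdot\|_\fp$ be the normalized absolute values defining $h$. Let $\eta>0$ and, for $\fp\in S$, let $L_{\fp,1},\ldots,L_{\fp,n}$ be independent linear forms over $K$. The subspace theorem \cite[Theorem 7.2.2]{BG} states that
$$
\prod_{\fp\in S}\prod_i\|L_{\fp,i}(y)\|_\fp\cdot\prod_{\fp\notin S}\|y\|_\fp^n\geq\exp(-\eta h(y))
$$
for all $y\in K^n$ outside finitely many proper subspaces.

The sequence $y=(\gamma_ic_{j_i})_i$ avoids these subspaces along the ultrafilter. Take the coordinate forms at $\fp\neq\fp_0$, and at $\fp_0$ the forms with $L_{\fp_0,i}(y)=b_i$. Use $\|y_i\|_\fp\le\|\gamma_i\|_\fp\|c\|_\fp$ and the product formula. We get
$$
\prod_i\frac{\|b_i\|_{\fp_0}}{\|\gamma_i\|_{\fp_0}\|c\|_{\fp_0}}\geq\exp(-nh(c)-\eta h(y)).
$$
Now $\|\cdot\|_{\fp_0}=|\cdot|^t$ with $t\geq1/\kappa$. Take logarithms, divide by $\sh$, pass to the limit, and let $\eta$ tend to $0$.
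\end{proof}

Let $\Gamma$ be a finitely generated group of $S$-units whose elements are linearly independent over $K$. Then $\Gamma$ is free, and $K[\Gamma]$ is a subring of ${}^*K$. As before, $\ord$ denotes the minimum of $v$ on the support of an element of $K[\Gamma]$. The next result says that the inequalities satisfied by a vector $c$ of small height are also satisfied formally by many polynomial vectors of small width.

\begin{prop}[Transfer]\label{prop:transfer}
Let $c\in{}^*K^M$ be nonzero, and let $s$ be the rank of its coordinates over $K[\Gamma]$. Let $n\in v(\Gamma)$ satisfy $n>\kappa\hat h(c)$. Let $\mathcal J\subset K[\Gamma]^M$ be finite, and let $\eta>0$. Then there are a real number $y$, a nonempty finite set $\Sigma\subset\Gamma$ with $v(\Sigma)\subset[y,y+n]$, and a $K$-space $\mathcal X$ of vectors in $K[\Gamma]^M$ supported in $\Sigma$, such that
$$
\dim\mathcal X\geq\Big(\Big(1-\frac{\kappa\hat h(c)}n\Big)s-\eta\Big)|\Sigma|
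$$
and
$$
\ord(x\cdot R)\geq y+v(c\cdot R)-v(c)\qquad(x\in\mathcal X,\ R\in\mathcal J).
$$
In particular, $x\cdot R=0$ if $c\cdot R=0$.
\end{prop}

\begin{proof}
Dividing $c$ by its largest coordinate, we may assume that $v(c)=0$. Choose a basis $\gamma_1,\ldots,\gamma_p$ of $\Gamma$ such that $n$ is a positive integer multiple of $v(\gamma_1)$. Let $T$ be a large multiple of $n$, and let $J$ be an integer which is large compared with $T$. Set
$$
\Pi=\{\gamma=\gamma_1^{\mu_1}\cdots\gamma_p^{\mu_p}\;:\;0\le v(\gamma)<T,\ |\mu_i|\le J\text{ for }i\geq2\}.
$$
For $0\le t\le T-n$, the slice $\Pi_t=\{\gamma\in\Pi:t\le v(\gamma)<t+n\}$ has exactly $m_0=(2J+1)^{p-1}n/v(\gamma_1)$ elements. Let $V$ be the $K$-span of the $\gamma c_j$ with $\gamma\in\Pi$. Then $\dim V\geq sm_0T/n$.

Let $V_{<t}$ be the span of those $\gamma c_j$ with $v(\gamma)<t$, and let $V^{\geq t}=\{b\in V:v(b)\geq t\}$. Extract a basis from the $\gamma c_j$ greedily, by increasing $v(\gamma)$. Choose a second basis adapted to the filtration $(V^{\geq t})$. For these two bases, Lemma~\ref{lem:sub} reads
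$$
\int_0^\infty\dim V^{\geq t}\,dt\le\int_0^T\codim V_{<t}\,dt+\kappa\hat h(c)\dim V .
$$

Let $g(t)$ be the codimension of $V_{<t}+V^{\geq t+n}$ in $V$. We have
$$
\codim V_{<t}-\dim V^{\geq t+n}\le g(t)\le Mm_0,
$$
and $\codim V^{\geq t}\le Mm_0$ for $t\le n$. Therefore
$$
\int_0^Tg(t)\,dt\geq\int_0^n\dim V^{\geq t}\,dt-\kappa\hat h(c)\dim V\geq\Big(1-\frac{\kappa\hat h(c)}n\Big)sm_0T-nMm_0 .
$$

Let $J_0$ bound $|v(\gamma)|$ and the exponents $|\mu_i|$ of every quotient $\gamma$ of two monomials occurring in the same $R\in\mathcal J$. If $T$ is large, independently of $J$, we can find $t\in[J_0,T-n-J_0]$ with
$$
g(t)\geq\big((1-\kappa\hat h(c)/n)s-\eta/2\big)m_0 .
$$
Consider the linear forms $\varphi$ on $V$ that vanish on $V_{<t}+V^{\geq t+n}$, and also on the $\gamma c_j$ for which $\gamma\in\Pi_t$ has an exponent $|\mu_i|>J-J_0$ with $i\geq2$. The latter conditions number at most $\eta m_0/2$ when $J$ is large.

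With such a form we associate the vector $x$ defined by
$$
x_j=\sum_{\gamma\in\Pi}\varphi(\gamma c_j)\gamma^{-1}.
$$
The map $\varphi\mapsto x$ is injective, and $x$ is supported in $\Sigma=\Pi_t^{-1}$. We take for $\mathcal X$ the image of this map, and $y=-t-n$.

Let $R=(\sum_{\gamma'}R_{j,\gamma'}\gamma')_j$ belong to $\mathcal J$. The coefficient of $\gamma^{-1}$ in $x\cdot R$ is the sum of the terms $R_{j,\gamma'}\varphi(\gamma\gamma'c_j)$ with $\gamma\gamma'\in\Pi$. If one of these terms is nonzero, our choice of $t$ and $\varphi$ ensures that $\gamma\gamma'\in\Pi$ for every $\gamma'$ occurring in $R$. The coefficient then equals $\varphi(\gamma\,c\cdot R)$. This vanishes when $v(\gamma)+v(c\cdot R)\geq t+n$, that is, when $v(\gamma^{-1})\le y+v(c\cdot R)$.
\end{proof}

\begin{coro}\label{coro:thin}
Let $n\in v(\Gamma)$ satisfy $n>M\kappa\hat h(c)$. Then the space $\{R\in K(\Gamma)^M:c\cdot R=0\}$ is the common kernel of linear forms $x\in K[\Gamma]^M$ supported in a set $\{y\le v\le y+n\}$.
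\end{coro}

\begin{proof}
Take for $\mathcal J$ a spanning set of this space. Then $\mathcal X$ lies in its orthogonal, which has dimension $s$ over $K(\Gamma)$. For small $\eta$ we have $\dim\mathcal X>(s-1)|\Sigma|$. A $K(\Gamma)$-subspace of dimension $s'$ projects injectively to $s'$ coordinates. So its vectors supported in $\Sigma$ form a $K$-space of dimension at most $s'|\Sigma|$. Hence $\mathcal X$ spans the orthogonal.
\end{proof}

\section{Independence of the iterated matrices}\label{sec:indep}

We return to our reduced systems and assume that the pairs $(q_i,\alpha_i)$ are pairwise inequivalent. Let $K$ be a number field over which the $\alpha_i$, $A_i$, $F_i$ and $Y_i$ are defined. Choose $S$ so that the $\alpha_i$ are $S$-units.

Fix a scale $\sh$ and a real number $\varepsilon>0$. Let $k_i\in{}^*\mathbb N$ be the largest integer with $q_i^{k_i}\log(1/|\alpha_i|)\le\varepsilon\sh$. Set
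$$
z_i=\alpha_i^{q_i^{k_i}},\qquad a_i=(A_i)_{k_i}(\alpha_i),\qquad a=(a_1,\ldots,a_r).
$$
Then $F_i(\alpha_i)=a_iF_i(z_i)$ and $\varepsilon/q_i\le v(z_i)\le\varepsilon$. By \eqref{eq:Ak}, $a\in\cH B^k$, where $B^k=(B_i^{k_i})_i$. Summing a geometric series shows that the entries of $a$ have $\hat h\le C\varepsilon$, where $C$ depends only on the systems.

Let $\Gamma$ be the group generated by the $z_i$, and let $\Lambda$ be its $\mathbb Q$-span in ${}^*\mathcal T$. The $z_i$ are pairwise independent. This is clear when $\alpha_i$ and $\alpha_j$ are independent. Otherwise $q_i$ and $q_j$ are independent, and an equation $q_i^{k_i}/q_j^{k_j}=\text{constant}$ has at most one solution in integers. So we are in the setting of Section~\ref{sec:several}.

The following lemma is a form of the theorem on sums of $S$-units \cite{Ev}. It shows in particular that $\Q[\Lambda]$ is a subring of ${}^*\Q$, so that Section~\ref{sec:transfer} applies to $\Gamma$.

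\begin{lem}\label{lem:units}
Let $\gamma_1,\ldots,\gamma_n\in\Lambda$ be distinct. Let $c_1,\ldots,c_n$ be sequences in a fixed number field, of height $O(\log\sh)$. If $\sum c_i\gamma_i=0$, then all the $c_i$ vanish.
\end{lem}

\begin{proof}
We first show that $h(\gamma)/\log\sh\to\infty$ for every $\gamma\ne1$ in $\Lambda$. On the $\mathbb Q$-span of the $\alpha_i$ in $\mathcal T$, the height is comparable to the maximum modulus of the coordinates in a basis. Some coordinate $b$ of $\gamma$ is a nonzero $\mathbb Q$-linear combination of the $q_i^{k_i}$. At the scale $\log\sh$, each $q_i^{k_i}$ has valuation $-1$. Complete $b$ to a basis of their span with some of the $q_i^{k_i}$. Then Lemma~\ref{lem:sub}, over $\mathbb Q$ and with $c=1$, gives $|b|\geq\sh^{1-o(1)}$, as required.

Now take a counterexample with $n$ minimal, so that $n\geq2$. We may assume that $\gamma_1=1$, and that the $\gamma_i$ are $S$-units of a number field containing the $c_i$. By minimality, any $n-1$ of the $c_i\gamma_i$ form a basis of their span. We work at the scale $\max_ih(\gamma_i)$, for which $\hat h(c_i)=0$. Lemma~\ref{lem:sub}, applied to any two of these bases, shows that all the $v(\gamma_i)$ are equal, hence zero. This holds at each place of $S$. So $\hat h(\gamma_i)=0$ for all $i$, which contradicts the choice of the scale.
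\end{proof}

\begin{prop}\label{prop:indep}
The point $a$ is saturated, and the elements of $\Gamma$ are linearly independent over $\Q(a)$.
\end{prop}

\begin{proof}
Fix $L$. Let $\bV$ be the space of polynomials over $K$ in the entries of $r$ matrices of the sizes of the $a_i$, of degree at most $L$ in each matrix. The group $\G$ acts on it by $(gR)(a)=R(ag)$. Let $\bN\subset\bV\otimes\Q$ be the $\cH$-stable subspace of polynomials that vanish on the coset $a\cH=\cH B^k=B^k\cH$. We shall prove that
\begin{equation}\label{eq:goal}
R\in\bV\otimes\Q[\Gamma]\text{ and }R(a)=0\quad\Longrightarrow\quad R\in\bN\otimes\Q[\Gamma].
\end{equation}

This implies the linear independence, and the stability of the locus of $a$ under $\cH$. It also implies that $a_i$ is generic in $\G_i$. Indeed, let $R$ be a polynomial over $\Q$ vanishing at $a_i$, and let $g\in\cH_i(\Q)$. By \eqref{eq:goal}, the linear recurrence $j\mapsto R(gB_i^j)$ has infinitely many zeros. By the Skolem--Mahler--Lech theorem, it vanishes on an arithmetic progression. As $\mathcal B_i$ is connected, $R$ vanishes on $g\mathcal B_i$. Hence $R$ vanishes on $\G_i$.

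To prove \eqref{eq:goal}, we first note that
\begin{equation}\label{eq:star}
\text{if }R'\in\bV\otimes\Q[\Lambda]\text{ vanishes on }a\cH,\text{ then }R'\in\bN\otimes\Q[\Lambda].
\end{equation}
This follows from Lemma~\ref{lem:units} applied to the relations $R'(B^kg)=0$, $g\in\cH(\Q)$, because $B^k$ has height $O(\log\sh)$.

Suppose that \eqref{eq:goal} fails for $R$. By linear disjointness, we may assume that $R\in\bV\otimes K[\Gamma]$. Write $\Phi(z)=(\Phi_i(z_i))_i$. Since $\bN$ is $\cH$-stable, the series $\Phi(z)^{-1}R$ has a coefficient outside $\bN$. The values of $v$ on its support are well-ordered, so we can write
$$
\Phi(z)^{-1}R=R^-+R^0+R^+ .
$$
Here $R^-$ has its coefficients in $\bN$. The part $R^0$ is a finite sum, is supported in a set $\{v=t\}$, and does not belong to $\bN\otimes\Q[\Lambda]$. Finally, $\ord R^+\geq t+\eta$ for some $\eta>0$.

We now repeat the construction of this section with a smaller number $\varepsilon'$, obtaining $k'$, $z'$, $a'$ and $\Gamma'$. Below, the constants $C$ do not depend on $\varepsilon'$. The difference $\ell=k-k'$ is a tuple of ordinary integers, and $\Gamma\subset\Gamma'\subset\Lambda$. With componentwise notation,
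$$
a=a'A_\ell(z'),\qquad A_\ell(z')=\Phi(z')B^\ell\Phi(z)^{-1},\qquad a'\cH B^\ell=a\cH .
$$
Apply Corollary~\ref{coro:thin} to $\Gamma'$ and to the values at $a'$ of the monomials of $\bV$. We obtain linear forms $x:\bV\to K[\Gamma']$, supported in a set $\{y\le v\le y+C\varepsilon'\}$. Their common kernel in $\bV\otimes K(\Gamma')$ consists of the polynomials vanishing at $a'$.

Let $x$ be one of these forms. As $A_\ell(z')R$ vanishes at $a'$, we have
$$
x\big(\Phi(z')B^\ell(R^-+R^0+R^+)\big)=0 .
$$
If $R'\in\bN$ and $g\in\cH(\Q)$, then $gB^\ell R'$ vanishes at $a'$, so $x(gB^\ell R')=0$. The same then holds for $g=\Phi(z')$, and the contribution of $R^-$ is zero. The entries of $\Phi(z')$ have $\ord\geq-C\varepsilon'$. Hence
$$
\ord x(\Phi(z')B^\ell R^0)=\ord x(\Phi(z')B^\ell R^+)\geq y+t+\eta-C\varepsilon' .
$$

By Corollary~\ref{coro:hahn}, the left-hand side is at most $y+t+C\varepsilon'$, unless the function $g\mapsto x(gB^\ell R^0)$ vanishes on $\cH$. For small $\varepsilon'$, this function must therefore vanish, for each of our forms $x$. So $gB^\ell R^0$ vanishes at $a'$ for all $g\in\cH(\Q)$. In other words, $R^0$ vanishes on $a\cH$. By \eqref{eq:star}, this contradicts the choice of $R^0$.
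\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

By Proposition~\ref{prop:red}, there are reduced systems with pairwise inequivalent pairs, and a rational map $\Psi$ as in Section~\ref{sec:several}, such that
$$
\bxi=\Psi(\omega),\qquad \Psi_0(\omega)\neq0,\qquad\text{where }\omega=(F_1(\alpha_1),\ldots,F_r(\alpha_r))\in Y .
$$
Let $K$ be any number field as in Section~\ref{sec:indep} over which $\Psi$ is defined, and let $\kappa$ be its degree. Fix $\D$. We keep the notation $Z$, $E_1,\ldots,E_M$, $C_0$ and $C_\D$ of Proposition~\ref{prop:several}, and we set
$$
U=C_0(4\kappa+2)N(Z;\D)+2 .
$$

\begin{prop}\label{prop:linear}
There is $c_0>0$ such that, for every nonzero $\tau\in K^M$,
$$
\Big|\sum_\nu\tau_\nu E_\nu(\omega)\Big|\geq c_0\,|\tau|\exp(-Uh(\tau)).
$$
\end{prop}

\begin{proof}
Suppose not. For each $l\geq2$, choose a vector $\tau^{(l)}$ that violates the inequality with $c_0=1/l$ and whose largest coordinate equals $1$. Take the scale $\sh_l=h(\tau^{(l)})+U^{-1}\log l$. The resulting $\tau\in{}^*K^M$ has a coordinate equal to $1$ and satisfies
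$$
\hat h(\tau)\le1,\qquad v\Big(\sum_\nu\tau_\nu E_\nu(\omega)\Big)\geq U .
$$

\emph{Choice of the parameters.} Let $\Delta\geq1$ bound the degrees of the $E_\nu$. For $\varepsilon>0$, construct $a$, $z_i$ and $\Gamma$ as in Section~\ref{sec:indep}. Let $\cP_L\subset{}^*K$ be the $K$-span of the monomials of degree at most $L$ in the entries of $a$, and put $p_L=\dim\cP_L$. We have $1\le p_L\le(L+1)^{d_1^2+\cdots+d_r^2}$. So there is an $L\geq\Delta$, bounded independently of $\varepsilon$, such that
\begin{equation}\label{eq:folner}
p_L-p_{L-\Delta}\le\frac{p_L}{4M}.
\end{equation}

Let $\pi_1,\ldots,\pi_{p_L}$ be a basis of $\cP_L$ made of monomials and containing $1$. Put $c=(\pi_i\tau_\nu)_{i,\nu}$, so that $v(c)\le0$. We fix $\varepsilon\le1$ so small that $C_\D\varepsilon\le1$, that $\hat h(c)\le2$, and that $v\geq-1$ on $\cP_L$. By Proposition~\ref{prop:indep}, the coordinates of $c$ have rank at least $p_L$ over $K[\Gamma]$. Let $n$ be a multiple of $v(z_1)$ in $[4\kappa,4\kappa+1]$.

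\smallskip
\emph{Transfer.} Expand formally
$$
E_\nu(a_1F_1(z_1),\ldots,a_rF_r(z_r))=\sum_{\gamma\in\Gamma}E_{\nu,\gamma}\,\gamma,\qquad E_{\nu,\gamma}\in\cP_\Delta .
$$
The $F_i$ converge near the origin, and the numerical value of the left-hand side is $E_\nu(\omega)$. Truncate the expansion in $z_1,\ldots,z_r$ at a sufficiently high degree. This gives a finite sum $\widetilde E_\nu$ with $v(E_\nu(\omega)-\widetilde E_\nu)\geq U$, whose coefficients agree with $E_{\nu,\gamma}$ for $v(\gamma)\le U$.

Let $\pi$ run through a basis of $\cP_{L-\Delta}$. Writing the coefficients of $\pi\widetilde E_\nu$ in the basis $(\pi_i)$, we get vectors $R_\pi$ with coordinates in $K[\Gamma]$ such that
$$
c\cdot R_\pi=\pi\sum_\nu\tau_\nu\widetilde E_\nu,\qquad v(c\cdot R_\pi)\geq U-1 .
$$
Apply Proposition~\ref{prop:transfer} to these vectors, with $\eta=1/8$. We obtain $y$, $\Sigma$ and $\mathcal X$ with
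\begin{equation}\label{eq:lower}
\dim\mathcal X\geq(p_L/2-1/8)|\Sigma|>p_L|\Sigma|/4 .
\end{equation}

We regard $x\in\mathcal X$ as a family of linear forms $x_{\nu,\gamma}$ on $\cP_L$, indexed by $1\le\nu\le M$ and $\gamma\in\Sigma$. Here $x_{\nu,\gamma}(\pi_i)$ is the coefficient of $\gamma$ in the coordinate $(i,\nu)$ of $x$. The inequalities $\ord(x\cdot R_\pi)\geq y+U-1$ then say that
\begin{equation}\label{eq:orth}
\sum_{\nu,\gamma}x_{\nu,\gamma}\big(\pi E_{\nu,\gamma'/\gamma}\big)=0\qquad\text{for all }\pi\in\cP_{L-\Delta}\text{ and }v(\gamma')<y+U-1 .
\end{equation}

\smallskip
\emph{Conclusion.} Consider the matrix $(E_{\nu,\gamma'/\gamma})$. Its rows are indexed by the $M|\Sigma|$ pairs $(\nu,\gamma)$, and its columns by the $\gamma'\in\Gamma$ with $v(\gamma')<y+U-1$. Since $a$ is saturated, Proposition~\ref{prop:several} applies, and the upper bound it gives is at most $y+U-2$. So the rows are linearly independent over $\Q(a)$.

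A nonsingular square submatrix of size $M|\Sigma|$ defines an injective $K$-linear map $\cP_{L-\Delta}^{M|\Sigma|}\to\cP_L^{M|\Sigma|}$. By \eqref{eq:orth}, every $x\in\mathcal X$ vanishes on its image. With \eqref{eq:folner}, this gives
$$
\dim\mathcal X\le M|\Sigma|\,(p_L-p_{L-\Delta})\le p_L|\Sigma|/4,
$$
which contradicts \eqref{eq:lower}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have $\bxi\in Z$. Proposition~\ref{prop:linear} holds for all $\D$ and all sufficiently large $K$. So a polynomial over $\Q$ that vanishes at $\bxi$ vanishes on $Z$. Thus $\bxi$ is generic in $Z$, and $N(Z;\D)=N(\bxi;\D)$.

Now fix $K$, and let $P$ be as in the theorem with $P(\bxi)\ne0$. Expressing the functions \eqref{eq:E} in the basis $(E_\nu)$, we get
$$
\Psi_0(\omega)^{D_1+\cdots+D_m}P(\bxi)=\sum_\nu\tau_\nu E_\nu(\omega).
$$
Here $\tau\neq0$ is the image of the coefficient vector of $P$ under a $K$-linear map that does not depend on $P$. Hence $h(\tau)\le\log H(P)+O(1)$. Liouville's inequality gives $\log|\tau|\geq-\kappa\log H(P)-O(1)$. The implied constants depend only on $\bxi$ and $\D$. Proposition~\ref{prop:linear} now yields $|P(\bxi)|\geq c(\D)H(P)^{-U-\kappa}$. This proves the theorem with $C=C_0(4\kappa+2)+\kappa+2$.
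\end{proof}

\begin{rem}\label{rem:disjoint}
Take for $\Psi$ the identity map. The proof shows that $\omega$ is generic in $Y_1\times\cdots\times Y_r$. So the algebras of $M$-values attached to pairwise inequivalent pairs are linearly disjoint over $\Q$, as first proved in \cite{AFld}.
\end{rem}

\section{Proofs of the corollaries and an example}\label{sec:coro}

\begin{proof}[Proof of Corollary~\ref{coro:measure}]
By Remark~\ref{rem:disjoint}, the numbers $\xi_i=f_i(\alpha_i)$ are algebraically independent. Hence $P(\bxi)\neq0$ and $N(\bxi;\D)=D_1\cdots D_r$, and Theorem~\ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro:S}]
Let $w_D(\xi)$ be the supremum of the real numbers $w$ for which $0<|P(\xi)|<H(P)^{-w}$ has infinitely many solutions $P\in\Z[X]$ of degree at most $D$. A transcendental number $\xi$ is an $S$-number when $w_D(\xi)/D$ is bounded. This is Theorem~\ref{thm:main} for $m=1$.
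\end{proof}

\begin{ex}
Let $f_{\mathfrak{tm}}$, $f_{\mathfrak{pf}}$ and $f_{\mathfrak{bs}}$ be the generating series of the Thue--Morse, paperfolding and Baum--Sweet sequences. They are $2$-Mahler functions. Consider
$$
\xi_1=f_{\mathfrak{tm}}(1/2),\qquad\xi_2=f_{\mathfrak{pf}}(1/3),\qquad\xi_3=f_{\mathfrak{bs}}(1/6),\qquad\xi_4=\sum_{n\geq0}2^{-3^n}.
$$
These are irrational automatic numbers, so they are transcendental \cite{AB}. Neither (i) nor (ii) holds, but the pairs $(2,1/2)$, $(2,1/3)$, $(2,1/6)$ and $(3,1/2)$ are pairwise inequivalent. Corollary~\ref{coro:measure} gives
$$
|P(\xi_1,\xi_2,\xi_3,\xi_4)|\geq c(\D)H(P)^{-CD_1D_2D_3D_4}
$$
for every nonzero integer polynomial $P$ with partial degrees at most $\D$. By Corollary~\ref{coro:S}, every nonconstant rational function of $\xi_1,\ldots,\xi_4$ with algebraic coefficients is an $S$-number. Examples are $\xi_1+\xi_2$ and $\xi_1\xi_2/(\xi_3+\xi_4)$.
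\end{ex}

\end{document}
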